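\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,text={140mm,240mm},centering]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{conj}[theo]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\nz}{\Z/n}
\newcommand{\Lam}{\Lambda}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\ol}{\overline}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}

\begin{document}

\title[Cohomological Hasse principle and Chebotarev density]
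{Cohomological Hasse principle and the Chebotarev density theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kato conjectured that the Hasse principle for Brauer groups extends to regular
proper arithmetic schemes of any dimension, and Kerz and Saito proved this away
from the characteristic. We give a shorter proof of their theorem over finite
fields and local integer rings. It works directly with finite coefficients and
uses neither Deligne's theory of weights nor the Bloch--Kato conjecture. Both are
replaced by the Chebotarev density theorem for a space of hyperplane arrangements.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A Brauer class of a global field is zero as soon as it is zero over every
completion. Kato \cite{K} proposed a generalization of this theorem to higher
dimensions. To a scheme $X$ of finite type over a finite field, or over the integers
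of a local field or a number field, he attached a complex $KC(X,\nz)$:
\[
\cdots\to\bigoplus_{x\in X_{(a)}}H^{a+1}(x,\nz(a))\to\cdots\to
\bigoplus_{x\in X_{(1)}}H^{2}(x,\nz(1))\to\bigoplus_{x\in X_{(0)}}H^{1}(x,\nz).
\]
The term of degree $a$ is the sum over the points of dimension $a$, and the homology
groups are written $KH_a(X,\nz)$. Over a non-empty open subscheme $B$ of the spectrum
of a number ring one uses a variant $KH_a(X/B,\nz)$, recalled in Section~\ref{kato}.
The cohomological Hasse principle consists of three statements.

\begin{conj}\label{c1}
If $X$ is smooth and proper over a finite field, $KH_a(X,\nz)$ vanishes for $a>0$.
\end{conj}

\begin{conj}\label{c2}
If $X$ is regular, and proper and flat over the integers of a local field,
$KH_a(X,\nz)$ vanishes for all $a$.
\end{conj}

\begin{conj}\label{c3}
If $X$ is regular, and proper and flat over $B$, $KH_a(X/B,\nz)$ vanishes for $a>0$.
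\end{conj}

Our purpose is to give a simpler proof of the main theorem of Kerz and Saito
\cite[Theorem 0.4]{KS}.

\begin{theo}[see Theorem \ref{main}]\label{t1}
For $n$ invertible on $X$, Conjectures \ref{c1} and \ref{c2} are true.
\end{theo}

As in \cite{KS}, this and a theorem of Jannsen on varieties over number fields give:

\begin{theo}[see Section \ref{kato}]\label{t2}
For $n$ invertible on $B$, Conjecture \ref{c3} is true.
\end{theo}

In dimension two the conjectures were settled by Kato \cite{K}, after work of
Colliot-Th\'el\`ene, Sansuc and Soul\'e \cite{CTSS}. General methods relying on
resolution of singularities were found by Jannsen \cite{J} and by Jannsen and Saito
\cite{JS1}. Kerz and Saito made the second method unconditional by means of Gabber's
alterations, and a preprint version of \cite{J} does the same for the first. All
these proofs treat the coefficients $\Q_\ell/\Z_\ell$ by Deligne's theory of weights,
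and then pass to $\nz$ by the Bloch--Kato conjecture, proved by Rost and Voevodsky.
The proof in \cite{KS} also needs configuration complexes and a functorial pullback
on Kato homology.

None of these four ingredients occurs in our proof of Theorem \ref{t1}. Besides
standard \'etale cohomology we use Gabber's theorems on purity and alterations,
Poonen's Bertini theorem, and the Chebotarev density theorem. The first three are
used in \cite{KS} as well. We bypass, rather than reprove, the axiomatic statement
\cite[Theorem 6.2]{KS}, and we say nothing on $p$-torsion in characteristic $p$.
Theorem \ref{t2} still depends on weights and on the Bloch--Kato conjecture through
Jannsen's theorem.

\medbreak
Here is the idea. The essential case is $a=d=\dim X$. There one has a class in
$H^{d+1}(U)$ without residues, where $U$ is the complement of a normal crossing
divisor with an ample component, and one must show that it vanishes generically. It
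is represented by a geometric class $\gamma\in H^d(\ol U)$ modulo the image of
$\varphi-1$, where $\varphi$ is the Frobenius. Remove a generic arrangement $L$ of
hyperplanes from $\ol U$. We show that, for a suitable representative $\gamma$,
\[
\gamma\in(\sigma-1)H^d(\ol U-L)
\]
for a \emph{single} element $\sigma$ of the monodromy group of $L$
(Section~\ref{tubes}). On a curve this says that a loop is the change in a path when
its endpoint is dragged around the loop. By the Chebotarev density theorem, $\sigma$
becomes a power of $\varphi$ for some special arrangement, and the class dies on the
complement of that arrangement (Section~\ref{top}). The degrees $a<d$ follow by
induction from the affine Lefschetz theorem. To reach the normal crossing case we
only need that the ordinary pullback in \'etale cohomology respects the codimension
of supports (Section~\ref{pullback}).

The induction by ample divisors and alterations is taken from \cite{JS1} and
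\cite{KS}. The closest precedent for Section~\ref{tubes} is Schnell's theorem
\cite{Sch}, answering a question of Clemens, that the primitive rational cohomology
of a sufficiently amply embedded complex projective manifold is generated by ``tube
classes''. We borrow the name. His proof rests on Picard--Lefschetz theory and
vanishing lattices. Ours glues field automorphisms, a device familiar from the model
theory of difference fields \cite{CH}. Section~\ref{pullback} retains the deformation
to the normal cone used in \cite{Ro} and \cite{KS}; see \cite{AK} and \cite{KZ} for
related functoriality statements over fields.


\section{Homology Theory}\label{homology}

Let $S$ be the spectrum of a finite field $k$, or of an excellent henselian discrete
valuation ring with finite residue field $k$. A bar denotes base change to the strict
henselization $\ol S$, and $\varphi\in\Gal(\ol k/k)=\Aut(\ol S/S)$ is the Frobenius.
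Fix $n$ invertible on $S$ and a finite free $\nz$-module $\Lam$ with a continuous
action of $\Gal(\ol k/k)$. For Theorem \ref{t1} one takes $\Lam=\nz$.

The dimension of an integral scheme $X$ of finite type over $S$ means $\dim T$ plus
the transcendence degree of $X$ over $T$, where $T$ is the closure of its image. For
$f:X\to S$ separated and of finite type, put
\[
H_a(X)=H^{2\delta+1-a}(X,Rf^!\Lam(\delta)),\qquad \delta=\dim S.
\]
These groups are covariant for proper maps and have localization sequences. Gabber's
purity theorem \cite{Ri} says that $Ri^!\Lam=\Lam(-c)[-2c]$ for a closed immersion $i$
of regular schemes of codimension $c$. It gives (cf.\ \cite[Lemma 1.8]{SS})
\begin{equation}\label{purity}
H_a(Z)=H_Z^{2d+1-a}(X,\Lam(d))
\end{equation}
for $Z$ closed in a regular $X$ of pure dimension $d$.

The residue field at a point of dimension $a$ has cohomological dimension at most
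$a+1$. So the niveau spectral sequence \cite{BO} of $H_*$ lies in the first quadrant.
Its bottom row is, up to signs, the Kato complex with coefficients $\Lam$ \cite{JSS},
whose homology we write $KH_a(X)$. The edge map
\[
\epsilon:H_a(X)\to KH_a(X)
\]
commutes with proper pushforward and with the localization sequences of both
theories, and it is bijective for $a=0$. Clearly $KH_a(X)=0$ for $a>\dim X$.

\begin{lem}\label{lift}
For $\alpha\in KH_a(X)$ there is a closed $W\subset X$ with $\dim W\le a-2$ such that
$\alpha|_{X-W}$ is in the image of $\epsilon$. In particular $\epsilon$ is surjective
for $a\le1$.
\end{lem}

\begin{proof}
Represent $\alpha$ by a class in $H_a(Z-Z')$, with $Z\supset Z'$ closed of dimensions
at most $a$ and $a-1$. Its boundary in $H_{a-1}(Z')$ vanishes at the points of
dimension $a-1$, hence outside a closed $W\subset Z'$ with $\dim W\le a-2$. So the
class extends to $Z-W$, and we push it forward to $X-W$.
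\end{proof}


\section{Log Complexes and Log-Pairs}\label{logpairs}

Let $F$ be an algebraically closed field with $n\in F^\times$. A finite family $L$ of
hypersurfaces in $\PP^N_F$ is \emph{transversal} to a smooth subvariety $Z$ if any $i$
of its members cut out a smooth subscheme of codimension $i$ in $Z$, possibly empty.
We also write $L$ for the union of the members.

\begin{defi}
A \emph{log complex} over $F$ is a bounded complex $\cP$ of sheaves of $\nz$-modules
on $\PP^N_F$ such that each $\cH^{-e}(\cP)$ is a finite direct sum of sheaves
$(\nz)_Z$, with $Z\subset\PP^N_F$ closed, smooth and connected of dimension $e$. These
$Z$ are the \emph{strata} of $\cP$.
\end{defi}

Let $j$ be the inclusion of $\PP^N-L$. Put $\cP\langle L\rangle=Rj_*j^*\cP$ and
\[
h(\cP)=H^0(\PP^N,\cP),\qquad h(\cP;L)=h(\cP\langle L\rangle)=H^0(\PP^N-L,\cP).
\]
These groups are finite. We omit from the notation the restriction maps obtained by
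enlarging $L$. The \emph{residue map} is the natural map
\[
\rho:h(\cP)\to H^0(\PP^N,\cH^0(\cP)).
\]

Let $b$ be a hypersurface transversal to the strata, and let $\cP_b$ be the cone of
$\cP\to\cP\langle b\rangle$. Purity on the strata gives
\begin{equation}\label{sheaves}
\cH^{-e}(\cP_b)=\cH^{-e-1}(\cP)|_b(-1),\qquad
\cH^{-e}(\cP\langle b\rangle)=\cH^{-e}(\cP)\oplus\cH^{-e}(\cP_b),
\end{equation}
the splitting being the edge map to $j_*j^*\cH^{-e}(\cP)=\cH^{-e}(\cP)$. Thus $\cP_b$
and $\cP\langle b\rangle$ are log complexes. So are the truncations of $\cP$. The
affine Lefschetz theorem \cite[XIV]{SGA4}, applied to the strata, gives
\begin{equation}\label{affine}
H^q(V,\cP)=0\quad\text{for $q>0$ and $V\subset\PP^N$ open and affine}.
\end{equation}
Hence, for $L$ non-empty, we have an exact sequence
\begin{equation}\label{gysin}
h(\cP;L)\to h(\cP;b,L)\xrightarrow{\ \partial\ }h(\cP_b;L)\to0.
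\end{equation}

Log complexes arise from the following objects. An integral $S$-scheme $X$ is called
\emph{vertical} if it equals its closed fibre $X_s$, and \emph{horizontal} otherwise.

\begin{defi}
A \emph{log-pair} $(X,Y)$ consists of an integral regular closed subscheme
$X\subset\PP^N_S$ and a reduced divisor $Y\subset X$ such that $Y^+$ has simple normal
crossings. Here $Y^+=Y$ if $X$ is vertical, and $Y^+=(Y\cup X_s)_{\rm red}$ otherwise.
The \emph{strata} are the vertical connected components of intersections of components
of $Y^+$, the empty intersection being $X$. A family of hypersurfaces over $S$ or
$\ol S$ is \emph{transversal} if its geometric closed fibre is transversal to all strata.
\end{defi}

The strata are smooth and projective over $k$. At a closed point of $X$, the
components of $Y^+$ through that point cut out a stratum. So adding a transversal
family to $Y^+$ gives again a simple normal crossing divisor (cf.\ \cite{JS2}).
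Poonen's theorem \cite[Theorem 1.3]{P} provides hypersurfaces over $k$ transversal to
finitely many smooth subvarieties and satisfying prescribed local conditions at
finitely many points. Lifting an equation to $S$, we get:

\begin{theo}[Bertini]\label{bertini}
For a log-pair $(X,Y)$ and a finite set of closed points of $X$, none of which is a
stratum, there is a transversal hypersurface $D\subset\PP^N_S$ through these points.
\end{theo}

Let $(X,Y)$ be a log-pair of dimension $d$ and let $j:U=X-Y\to X$ be the inclusion. If
$X$ is vertical, put $\cP=Rj_*\Lam(d)[d]$. Otherwise let $u$ be the inclusion of the
complement of the horizontal part $Y^h$ of $Y$, and put
\[
\cP=\operatorname{cone}\bigl(Ru_*\Lam(d)\to Rj_*\Lam(d)\bigr)[d].
\]
By purity, $R^qj_*\Lam$ is the sum of the sheaves $\Lam(-q)$ on the $q$-fold
intersections of components of $Y$, and likewise for $u$. So $\cP$ is a complex on
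$\PP^N_k$ with
\[
\cH^{-e}(\cP)=\bigoplus_Z\Lam(e)_Z,
\]
where $Z$ runs over the $e$-dimensional strata cut out by components of $Y$. In
particular $\ol\cP$ is a log complex.

\begin{lem}\label{compare}
\begin{itemize}
\item[(1)] For a non-empty transversal family $L$ over $\ol S$ and $q\ge d$, the map
$H^q(\ol U-L,\Lam(d))\to H^{q-d}(\PP^N_{\ol k}-L,\ol\cP)$ is bijective.
\item[(2)] For a transversal hypersurface $D$ over $S$, we have $H_a(U-D)=0$ for $a<d$, and
\[
H_d(U-D)=H^1(\PP^N_k-D,\cP)=h(\ol\cP;D)/(\varphi-1).
\]
\end{itemize}
\end{lem}

\begin{proof}
For (1) we may assume $X$ horizontal. We must show that $V=\ol X-\ol Y{}^h-L$ has no
cohomology in degrees $\ge d$ (cf.\ \cite[Lemma 3.4]{SS}). Let $v:V\to\ol X$ be the
inclusion. By purity, the formation of $Rv_*\Lam$ commutes with restriction to any
intersection of components of $\ol X_s$. By Mayer--Vietoris it commutes with
restriction to $\ol X_s$. Proper base change now gives $H^q(V,\Lam)=H^q(V_s,\Lam)$,
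and $V_s$ is affine of dimension at most $d-1$. Part (2) follows from (1),
\eqref{affine} and the Hochschild--Serre spectral sequence.
\end{proof}


\section{Tube Classes}\label{tubes}

This section is purely geometric. Let $\cP$ be a log complex over an algebraically
closed field $F$. A family $L$ of linear forms is \emph{generic} over $F$ if its
coefficients are algebraically independent over $F$. The corresponding hyperplanes,
denoted by the same letters, are then transversal to the strata. We write $F_L$ for an
algebraic closure of the field $F(L)$ generated by the coefficients.

Cohomology is invariant under extension of algebraically closed fields. So an
$F$-embedding $\sigma$ of such fields induces an isomorphism
$h(\cP;L)\to h(\cP;\sigma L)$. We shall repeatedly \emph{glue} automorphisms as
follows. Algebraically closed fields which are algebraically independent over an
algebraically closed field $F_0$ are linearly disjoint over it. Hence isomorphisms
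which permute these fields, and which all induce the same automorphism of $F_0$,
extend to an automorphism of the algebraic closure of the compositum.

\begin{defi}
A class $\gamma\in h(\cP)$ is a \emph{tube} if
\[
\gamma\in(\sigma-1)h(\cP;L)
\]
for some non-empty finite family $L$ generic over $F$ and some $\sigma\in\Aut(F_L/F)$
which permutes the members of $L$.
\end{defi}

Tubes are preserved by morphisms of log complexes. They form a subgroup, as one sees
by taking independent families and gluing over $F$. It is immediate from the
definition that $\gamma$ is a tube if its image in $h(\cP\langle L\rangle)$ is a tube
over $F_L$ for some generic $L$.

\begin{theo}\label{tube}
Every $\gamma\in h(\cP)$ with $\rho(\gamma)=0$ is a tube.
\end{theo}

The proof needs two lemmas. The first writes $\gamma$ as a sum of classes $(g-1)\mu$
with varying $g$.

\begin{lem}\label{pencil}
Assume $\cH^0(\cP)=0$. Let $(A,B)$ be a pair of linear forms over $F$, transversal to
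the strata. Let $\Omega$ be an algebraic closure of $F(t)$, and put
$G=\Aut(\Omega/F(t))$ and $b=B-tA$. Then the map from $h(\cP)$ to the coinvariants
$h(\cP;A,b)_G$ is zero.
\end{lem}

\begin{proof}
Consider $f=B/A:\PP^N-(A\cap B)\to\PP^1$. Let $Z$ be a stratum, of dimension $e\ge1$.
The blow-up of $Z$ in $Z\cap A\cap B$ is proper over $\PP^1$. It is smooth over $\PP^1$
along the exceptional divisor, which is itself smooth over $\PP^1$. So $Rf_*(\nz)_Z$
commutes with base change. By transversality no member of the pencil contains $Z$.
Thus the fibres of $f|_Z$ are affine of dimension at most $e-1$, and
$R^qf_*(\nz)_Z=0$ for $q\ge e$. It follows that $R^qf_*\cP=0$ for $q\ge0$.

Put $\cF=R^{-1}f_*\cP$ and $\Sigma=\{\infty,t\}\subset\PP^1_\Omega$. An affine curve has
cohomological dimension one, so
\[
h(\cP;A,b)=H^1(\PP^1_\Omega-\Sigma,\cF),
\]
and the map from $h(\cP)$ factors through $H^1(\PP^1,\cF)$. Since $A$ is transversal to
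the strata, $\cF$ is locally constant on an open neighbourhood $j:C\to\PP^1$ of
$\infty$. The group $H^1_c(C,\cF)$ surjects onto $H^1(\PP^1,\cF)$. So it suffices to
show that $H^1_c(C,\cF)\to H^1(\PP^1_\Omega-\Sigma,j_!j^*\cF)_G$ is zero. The Poincar\'e
dual of this map is
\[
H^1(C_\Omega,\Sigma;\cF^\vee(1))^G\to H^1(C,\cF^\vee(1)).
\]
The relative cohomology group classifies torsors $T$ with a point $p$ over $\infty$ and
a point $p'$ over $t$. The pair $(T,p)$ is defined over $F$ and has no non-trivial
automorphism. So if the class of $(T,p,p')$ is invariant, $G$ fixes $p'$. Then $T$ has
a section over the generic point of $C$, and is trivial.
\end{proof}

The second lemma moves the monodromy $g$ from $b$ to new hyperplanes, so that classes
belonging to different $g$ can be added.

\begin{lem}\label{transfer}
Let $b$ be a linear form generic over $F$, and put $E=F_b$. Let $g\in\Aut(E/F(b))$ and
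$\theta\in(g-1)h(\cP;b)$. If $\partial\theta\in h(\cP_b)$ is a tube over $E$, then
$\theta\in h(\cP\langle b\rangle)$ is a tube over $E$.
\end{lem}

\begin{proof}
Write $\partial\theta=(u-1)x$, where $L$ is generic over $E$, $u\in\Aut(E_L/E)$
permutes $L$, and $x\in h(\cP_b;L)$. By \eqref{gysin} we can lift $x$ to
$y\in h(\cP;b,L)$, and then
\[
(u-1)y=\theta+\nu\qquad\text{for some }\nu\in h(\cP;L).
\]

Take copies $L_1,L_2,\dots$ of $L$ which are jointly generic over $E$, and
$E$-isomorphisms $\iota_i:E_L\to E_{L_i}$ sending $L$ to $L_i$. Glue $g$ and the
identity of $F_{L_1,L_2,\dots}$ over $F$ to an automorphism $\tilde g$ of
$E_{L_1,L_2,\dots}$. Each $\iota_i^{-1}\tilde g\iota_i$ acts on the finite group
$h(\cP;b,L)$, so infinitely many of them act by the same automorphism $g_0$. Let $m$ be
the order of $g_0$. Keep $m$ of these copies, and rename them $L_1,\dots,L_m$. Let
$L_*$ be their union.

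Gluing over $E$ gives $\sigma\in\Aut(E_{L_*}/E)$ with
\[
\sigma\iota_i=\iota_{i+1}\quad(i<m),\qquad\sigma\iota_m=\iota_1u.
\]
Put $\sigma'=\sigma\tilde g$. Both $\sigma$ and $\sigma'$ fix $b$ and permute $L_*$, and
they agree on $F_{L_*}$. On $h(\cP;b,L)$ we have $\sigma^m\iota_1=\iota_1u$ and
$\sigma'^m\iota_1=\iota_1ug_0^m=\iota_1u$. With $\nu_1=\iota_1\nu\in h(\cP;L_*)$, this
gives
\[
\theta+\nu_1=(\sigma^m-1)\iota_1y=(\sigma'^m-1)\iota_1y.
\]
Moreover $\theta$ is in the image of $\sigma'-1$, because $\sigma'|_E=g$. Therefore
\begin{equation}\label{two}
\theta+\nu_1\in(\sigma-1)h(\cP;b,L_*),\qquad\nu_1\in(\sigma'-1)h(\cP;b,L_*).
\end{equation}

Let $b'$ be a linear form generic over $E_{L_*}=F_{b,L_*}$. Choose an
$F_{L_*}$-isomorphism $\tau:F_{b,L_*}\to F_{b',L_*}$ sending $b$ to $b'$. It fixes
$\nu_1$, so $\nu_1\in(\tau\sigma'\tau^{-1}-1)h(\cP;b',L_*)$. Glue $\sigma$ and
$\tau\sigma'\tau^{-1}$ over $F_{L_*}$ to an automorphism $\sigma''$ of $E_{b',L_*}$. It
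is the identity on $E$ and permutes the generic family $(b',L_*)$. By \eqref{two}, both
$\theta+\nu_1$ and $\nu_1$ lie in $(\sigma''-1)h(\cP;b,b',L_*)$. Hence so does $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tube}]
We use induction on the largest dimension of a stratum, for all $F$ at once. Since
$\gamma$ comes from $h(\tau_{\le-1}\cP)$, we may assume $\cH^0(\cP)=0$. This also
settles dimension zero.

Let $(A,B)$ be generic over $F$, and define $G$ and $b$ as in Lemma \ref{pencil}, over
the field $F_{A,B}$. Then $(A,b)$ is generic over $F$, and $G$ acts on $F_{A,b}$ fixing
$F_A(b)$. Put $\cQ=\cP\langle A\rangle$ and $h=h(\cQ;b)=h(\cP;A,b)$. By \eqref{sheaves},
after trivializing the Tate twists over $F$, the target of $\rho\partial$ on $h$ is
\[
H^0(\cH^0(\cQ_b))=M\oplus M',\qquad M=H^0(\cH^{-1}(\cP)|_b),\quad
M'=H^0(\cH^{-2}(\cP)|_{A\cap b}).
\]
The group $G$ acts trivially on $M'$, because $A\cap b=A\cap B$. The $\nz$-module $M$
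has a basis permuted by $G$, given by the points where $b$ meets the one-dimensional
strata. The first component $r:h\to M$ of $\rho\partial$ is the composite
$h\to h(\cP_b;A)\to M$. It is surjective by \eqref{gysin}, and by \eqref{affine} for
$\tau_{\le-1}\cP_b$.

Suppose $\mu\in h$ and $g\in G$ fixes $r(\mu)$. Then $\theta=(g-1)\mu$ satisfies
$\rho\partial\theta=0$. The strata of $\cQ_b$ have smaller dimension, so
$\partial\theta$ is a tube by induction. By Lemma \ref{transfer}, applied to $\cQ$ over
$F_A$, the class $\theta$ is a tube over $F_{A,b}$. Let $I\subset h$ be the subgroup
generated by all these $\theta$. It is $G$-stable, lies in $\ker r$, and consists of
tubes over $F_{A,b}$.

Every element of $h/I$ is fixed by the stabilizer of its image in $M$. So $G$ acts
trivially on $\ker r/I$, and by lifting one basis vector from each orbit we obtain an
equivariant section of $h/I\to M$. Therefore $\ker r/I$ injects into $(h/I)_G$. The
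image of $\gamma$ lies in $\ker r$, and it vanishes in $h_G$ by Lemma \ref{pencil}. So
it lies in $I$, and $\gamma$ is a tube.
\end{proof}


\section{Vanishing in Top Degree}\label{top}

We use the Chebotarev density theorem in the following form \cite{Se}. Let $T$ be a
connected normal variety of positive dimension over a finite field. Then every
conjugacy class in a finite quotient of $\pi_1(T)$ is the Frobenius class of a closed
point.

\begin{prop}\label{topdegree}
Let $(X,Y)$ be a log-pair of dimension $d\ge1$, put $U=X-Y$, and let
$\beta\in H_d(U)=H^{d+1}(U,\Lam(d))$. If $\epsilon(\beta)$ extends to $KH_d(X)$, then
$\beta$ vanishes on a non-empty open subscheme, that is, $\epsilon(\beta)=0$.
\end{prop}

\begin{proof}
We may assume $Y=Y^+$. Let $\cP$ be the complex of $(X,Y)$, and put
$\cP'=\tau_{\le-1}\cP$.

\smallskip\noindent
\emph{Step 1: the image of $\beta$ in $H^1(\PP^N_k,\cP)$ lifts to a class
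$\beta'\in H^1(\PP^N_k,\cP')$.}
The obstruction has a component $\chi\in H^1(x,\Lam)$ for each zero-dimensional stratum
$x$. Let $t_1,\dots,t_d$ be local equations of the components of $Y$ at $x$. Over the
henselization at $x$ we have $\beta=\pm\chi\cup\{t_1,\dots,t_d\}$, by purity and
Hochschild--Serre. So $\pm\chi$ is obtained from $\beta$ by taking successive residues
along $t_1,\dots,t_d$. The first of these residues is zero by assumption.

\smallskip\noindent
\emph{Step 2: for a suitable transversal $D$, the class $\beta|_{U-D}$ is represented by
a tube $\gamma\in h(\ol\cP\langle D\rangle)$.}
Let $C$ be the disjoint union of the one-dimensional strata. The map
$\cP'\to\cH^{-1}(\cP)[1]$ sends $\beta'$ to a class $\beta_C\in H^2(C,\Lam(1))$. By
F.~K.~Schmidt's theorem, $C$ carries a divisor $z$ of degree one on every component of
$\ol C$. Move $z$ off the zero-dimensional strata, and choose $D$ through its support
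by Theorem \ref{bertini}.

Let $\lambda$ be the image of $\beta_C$ in $H^2(\ol C,\Lam(1))^\varphi=H^0(C,\Lam)$.
The class $\beta_C-\lambda\cup c_1(z)$ vanishes on $\ol C$ and equals $\beta_C$ on $C-D$.
So $\beta_C|_{C-D}$ comes from $H^1(\ol C,\Lam(1))/(\varphi-1)$.

Represent $\beta'|_{\PP^N_k-D}$ by $\gamma'\in h(\ol\cP{}';D)$. The map
$h(\ol\cP{}';D)\to H^1(\ol C-D,\Lam(1))$ is surjective, by \eqref{affine} for
$\tau_{\le-2}\ol\cP$. After changing $\gamma'$ by an element in the image of
$\varphi-1$, we may therefore assume that its image extends to $\ol C$. By
\eqref{sheaves}, the residue $\rho(\gamma')$ for the log complex
$\ol\cP{}'\langle D\rangle$ consists of the residues of this image at $\ol C\cap D$. So
it is zero, and $\gamma'$ is a tube by Theorem \ref{tube}. Its image $\gamma$ in
$h(\ol\cP\langle D\rangle)$ represents $\beta|_{U-D}$ by Lemma \ref{compare}(2).

\smallskip\noindent
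\emph{Step 3: specialization.}
We have $\gamma\in(\sigma-1)h(\ol\cP;D,L)$, where $L$ consists of $r$ linear forms
generic over $\ol k$, and $\sigma$ permutes them. Let $T$ be the $k$-variety of
unordered $r$-tuples $L'$ of distinct non-zero linear forms such that $(D,L')$ is
transversal. It is smooth and geometrically connected. After shrinking $T$, the groups
$h(\ol\cP;D,L')$ are the stalks of a locally constant sheaf, by generic base change
\cite[Th\'eor\`eme 1.9]{D}. Over a finite extension $k_1$ of $k$ the class $\gamma$
defines a global section of this sheaf. The family $L$ is a geometric generic point of
$T_{k_1}$, and $\sigma$ defines an element of $\pi_1(T_{k_1})$.

Since $\gamma$ is invariant, the condition that it lie in the image of $\sigma-1$ depends
only on the conjugacy class of $\sigma$ in the finite monodromy group. By the Chebotarev
density theorem it holds for the Frobenius of some closed point. Thus there are
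$L'\in T(\ol k)$ and $m\ge1$ such that $\varphi^m$ permutes $L'$ and
\[
\gamma\in(\varphi^m-1)h(\ol\cP;D,L').
\]
Lift $L'$ to $\ol S$ by taking Teichm\"uller representatives of the coefficients, so
that $\varphi^m$ still permutes it. Choose a non-empty open $U'\subset U-D$ with
$\ol U{}'$ disjoint from $L'$. By Lemma \ref{compare}(1), the restriction of $\gamma$ to
$H^d(\ol U{}',\Lam(d))$ is in the image of $\varphi^m-1$, hence of $\varphi-1$. So
$\beta|_{U'}=0$.
\end{proof}


\section{Pullback of Supports}\label{pullback}

\begin{prop}\label{alter}
Let $\pi:X'\to X$ be a proper, surjective and generically finite morphism of integral
regular $S$-schemes, with $X'$ projective over $S$. For $\alpha\in KH_a(X)$ let $W$ be as
in Lemma \ref{lift}. Then there is $\alpha'\in KH_a(X')$ such that
$\pi_*\alpha'=\deg(\pi)\alpha$ and $\alpha'|_{X'-\pi^{-1}W}$ is in the image of $\epsilon$.
\end{prop}

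Call a morphism $f:P'\to P$ of regular schemes \emph{good} if it has the following
property. For every closed $W\subset P$ of codimension $\ge c$ and every
$\gamma\in H^*_W(P,\Lam(*))$, the class $f^*\gamma\in H^*_{f^{-1}W}(P',\Lam(*))$ comes
from a class supported on a closed subset of $f^{-1}W$ of codimension $\ge c$ in $P'$.

\begin{lem}\label{good}
The morphism $\pi$ is good.
\end{lem}

\begin{proof}
Flat morphisms are good, and so are composites of good morphisms. We use the following
observation.
\begin{itemize}
\item[$(*)$] If $i:E\to M$ is a regular principal divisor in a regular scheme and
$W\subset E$ is closed, then $i^*:H^*_W(M)\to H^*_W(E)$ is zero.
\end{itemize}
Indeed, $i^*$ is induced by $\Lam(-1)[-2]=Ri^!\Lam\to\Lam$, which is multiplication by
$c_1(\cO(E))=0$.

\emph{The inclusion of any regular divisor $E\subset M$ is good.} A component of
$W\cap E$ of codimension less than $c$ in $E$ is a component of $W$. Near its generic
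point we have $W\subset E$ and $E$ is principal, so $\gamma|_E$ vanishes there by $(*)$.
Now apply excision and the localization sequence.

Factor $\pi$ as a closed immersion $X'\to P=\PP^N_X$ followed by the flat projection.
Let $E$ be the total space of the normal bundle. The immersion is the zero section
$X'\to E$ followed by the map $E\to X'\to P$. We show that both are good.

Choose a surjection onto $E$ from a direct sum $E'$ of line bundles on $X'$. The map
$E'\to E$ is flat, and the zero section of $E'$ is a composite of inclusions of regular
divisors. So $X'\to E$ is good.

Let $q:M\to P$ be the deformation to the normal cone \cite[Chapter 5]{F}. It is regular
and contains $E$ as a principal divisor with complement $P\times\mathbb G_m$, and $q|_E$
is the given map. For $W\subset P$ of codimension $\ge c$, let $\widetilde W\subset M$
be the closure of $W\times\mathbb G_m$. On $M-\widetilde W$ the support $q^{-1}W$ lies in
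$E$. So by $(*)$ the class $(q|_E)^*\gamma$ vanishes outside $\widetilde W\cap E$, which
has codimension $\ge c$ in $E$. Thus $E\to P$ is good.
\end{proof}

\begin{proof}[Proof of Proposition \ref{alter}]
Write $\alpha|_{X-W}=\epsilon(\beta)$, and use \eqref{purity} to pull back $\beta$ and
$\partial\beta\in H_{a-1}(W)$. By Lemma \ref{good}, the class
$\partial\pi^*\beta=\pi^*\partial\beta\in H_{a-1}(\pi^{-1}W)$ comes from a closed subset
of dimension $\le a-2$. So it is killed by $\epsilon$. Hence $\epsilon(\pi^*\beta)$
extends to some $\alpha'\in KH_a(X')$.

We have $\pi_*\pi^*\beta=\deg(\pi)\beta$, since the composite
$\Lam\to R\pi_*\Lam\to\Lam$ can be computed at the generic point. So
$\pi_*\alpha'-\deg(\pi)\alpha$ vanishes on $X-W$, and comes from $KH_a(W)=0$.
\end{proof}


\section{Main Theorem}\label{maintheo}

\begin{theo}\label{main}
Let $S$ and $\Lam$ be as in Section~\ref{homology}, and let $X$ be regular, connected and
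proper over $S$. Then $KH_a(X)=0$ for $a>0$. The group $KH_0(X)$ is zero if $X$ is
horizontal. If $X$ is vertical, it is the group of coinvariants of $\Lam$ under the
absolute Galois group of the field $H^0(X,\cO_X)$.
\end{theo}

We use Gabber's theorem \cite[Theorems 2.1 and 2.4]{IT} in the following form. It
includes Chow's lemma and the usual blow-ups which make a normal crossing divisor simple.

\begin{theo}[Gabber]\label{gabber}
Let $X$ be integral and proper over $S$, let $W\subsetneq X$ be closed, and let $\ell$ be
a prime invertible on $S$. There are a log-pair $(X',Y)$ and a surjective, generically
finite $\pi:X'\to X$ of degree prime to $\ell$ with $\pi^{-1}W\subset Y$.
\end{theo}

\begin{lem}\label{induct}
Assume Theorem \ref{main} in dimensions less than $d$. Let $(X,Y)$ be a log-pair, let $D$
be a transversal hypersurface, and put $V=X-Y-D$.
\begin{itemize}
\item[(1)] If $\dim X<d$, then $\epsilon:H_a(V)\to KH_a(V)$ is surjective for all $a$.
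\item[(2)] If $\dim X=d$, then $KH_a(X)\to KH_a(V)$ is injective for $0<a<d$.
\end{itemize}
\end{lem}

\begin{proof}
Suppose first $Y=\emptyset$, and consider the exact sequence
\[
KH_a(X\cap D)\to KH_a(X)\to KH_a(V)\to KH_{a-1}(X\cap D).
\]
As $X\cap D$ is regular and proper, this proves (2). In case (1) it gives $KH_a(V)=0$ for
$a\ge2$, and Lemma \ref{lift} covers $a\le1$.

We continue by induction on the dimension and on the number of components of $Y$. Let
$Y_1$ be a component and $Y'$ the union of the others. Put $V'=X-Y'-D$ and $Z=V'\cap Y_1$,
so that $V=V'-Z$. The schemes $V'$ and $Z$ belong in the same way to the log-pairs
$(X,Y')$ and $(Y_1,Y_1\cap Y')$.

For (1) we may assume $a\le\dim X$. Then $H_{a-1}(V')=0$ by Lemma \ref{compare}(2), so
$H_a(V)\to H_{a-1}(Z)$ is surjective. Since $\epsilon$ is surjective for $V'$ and $Z$,
the exact sequence $KH_a(V')\to KH_a(V)\to KH_{a-1}(Z)$ shows that it is surjective
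for $V$.

For (2), the kernel of $KH_a(V')\to KH_a(V)$ is the image of $KH_a(Z)$. By (1) it is the
image of $H_a(Z)$, and this map factors through $H_a(V')=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $d=\dim X$. We have $KH_0(X)=H^{2d+1}(X,\Lam(d))$. For horizontal $X$ this vanishes
by proper base change, as $X_s$ has cohomological dimension at most $2d-1$. For vertical
$X$ it equals $H^{2d}(\ol X,\Lam(d))/(\varphi-1)$, which is the asserted group.

For the higher degrees we may assume that $n$ is a power of a prime $\ell$, and we use
induction on $d$. Let $\alpha\in KH_a(X)$ with $1\le a\le d$. Choose $W$ by Lemma
\ref{lift}, then $\pi$ and $(X',Y)$ by Theorem \ref{gabber}, and then $\alpha'$ by
Proposition \ref{alter}. As $\deg(\pi)$ is prime to $\ell$, it suffices to show
$\alpha'=0$. We know that $\alpha'|_{X'-Y}=\epsilon(\beta)$ for some $\beta\in H_a(X'-Y)$.

If $a=d$, then $\epsilon(\beta)=0$ by Proposition \ref{topdegree}. So $\alpha'$ comes
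from $KH_d(Y)=0$.

If $a<d$, choose a transversal $D$ by Theorem \ref{bertini}. Then $\beta$ vanishes on
$X'-Y-D$ by Lemma \ref{compare}(2), and $\alpha'=0$ by Lemma \ref{induct}(2).
\end{proof}

\begin{rem}
By passage to the direct limit, Theorem \ref{main} holds for
$\Lam=T\otimes\Q_\ell/\Z_\ell$, where $T$ is any finite free $\Z_\ell$-module with a
continuous action of $\Gal(\ol k/k)$ and $\ell$ is invertible on $S$. This includes the
admissible coefficients of \cite[Theorem 8.1]{KS}, with no condition on weights. For
Tate twists over a finite field, compare \cite{Pi}.
\end{rem}


\section{Kato's Conjectures}\label{kato}

Theorem \ref{t1} is the case $\Lam=\nz$ of Theorem \ref{main}. For completeness we
recall how Theorem \ref{t2} follows. The deduction is that of \cite[Section 8]{KS}.

Let $K$ be a number field. For a variety $V$ over $K$ or over a completion $K_v$, let
$KC^{(1)}(V)$ be Kato's complex with $\bigoplus_{x\in V_{(a)}}H^{a+2}(x,\nz(a+1))$ in
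degree $a$. For $V$ over $K$, let $KC(V/K)$ be the cone of
$KC^{(1)}(V)\to\bigoplus_vKC^{(1)}(V_{K_v})$, where $v$ runs over all places.

\begin{theo}[Jannsen \cite{J}]\label{jannsen}
If $V$ is smooth, projective and connected over $K$, the homology of $KC(V/K)$ is
concentrated in degree zero, where the trace identifies it with $\nz$.
\end{theo}

The same then holds for smooth proper $V$. Indeed, by localization and induction on the
dimension, blowing up a smooth centre does not change the homology, and weak
factorization \cite{AKMW} connects $V$ to a projective variety by such blow-ups and their
inverses.

Let $X$ be of finite type over a non-empty open $B\subset\Spec\cO_K$. After separating
the points of the generic fibre from those of the closed fibres $X_v$, the complex which
defines $KH_*(X/B,\nz)$ is the cone of
\[
KC^{(1)}(X_K)\to\bigoplus_{v\in B}KC(X_v,\nz)\ \oplus\
\bigoplus_{v\notin B}KC^{(1)}(X_{K_v}).
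\]

\begin{proof}[Proof of Theorem \ref{t2}]
For $v\in B$, the $v$-component of this map factors through the residue map
$KC^{(1)}(X_{K_v})\to KC(X_v,\nz)$. The cone of the residue map is the Kato complex of
the regular scheme $X\times_B\Spec\cO_{K_v}$, which is acyclic by Theorem \ref{main}. So
$KH_*(X/B,\nz)$ is the homology of $KC(X_K/K)$. As $X_K$ is smooth and proper, Theorem
\ref{jannsen} completes the proof.
\end{proof}


\begin{thebibliography}{AKMW}

\bibitem[AKMW]{AKMW} D. Abramovich, K. Karu, K. Matsuki and J. W\l odarczyk,
\emph{Torification and factorization of birational maps}, J. Amer. Math. Soc. 15 (2002).

\bibitem[AK]{AK} D. Arapura and S.-J. Kang,
\emph{Functoriality of the coniveau filtration}, arXiv:math/0501347.

\bibitem[BO]{BO} S. Bloch and A. Ogus,
\emph{Gersten's conjecture and the homology of schemes},
Ann. Sci. \'Ecole Norm. Sup. (4) 7 (1974), 181--202.

\bibitem[CH]{CH} Z. Chatzidakis and E. Hrushovski,
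\emph{Model theory of difference fields}, Trans. Amer. Math. Soc. 351 (1999).

\bibitem[CTSS]{CTSS} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc and C. Soul\'e,
\emph{Torsion dans le groupe de Chow de codimension deux},
Duke Math. J. 50 (1983).

\bibitem[D]{D} P. Deligne,
\emph{Th\'eor\`emes de finitude en cohomologie $\ell$-adique},
in SGA $4\frac12$, Lecture Notes in Math. 569, Springer, 1977.

\bibitem[F]{F} W. Fulton, \emph{Intersection Theory}, 2nd ed., Springer, 1998.

\bibitem[IT]{IT} L. Illusie and M. Temkin,
\emph{Gabber's modification theorem (log smooth case)},
Ast\'erisque 363--364 (2014), Expos\'e X, 167--212.

\bibitem[J]{J} U. Jannsen, \emph{Hasse principles for higher-dimensional fields},
Ann. of Math. 183 (2016), 1--71; preprint versions at arXiv:0910.2803.

\bibitem[JS1]{JS1} U. Jannsen and S. Saito,
\emph{Kato conjecture and motivic cohomology over finite fields}, arXiv:0910.2815.

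\bibitem[JS2]{JS2} U. Jannsen and S. Saito,
\emph{Bertini theorems and Lefschetz pencils over discrete valuation rings, with
applications to higher class field theory}, arXiv:0911.1470.

\bibitem[JSS]{JSS} U. Jannsen, S. Saito and K. Sato,
\emph{\'Etale duality for constructible sheaves on arbitrary schemes},
J. reine angew. Math. 688 (2014).

\bibitem[K]{K} K. Kato, \emph{A Hasse principle for two dimensional global fields},
J. reine angew. Math. 366 (1986).

\bibitem[KS]{KS} M. Kerz and S. Saito,
\emph{Cohomological Hasse principle and motivic cohomology for arithmetic schemes},
Publ. Math. IH\'ES 115 (2012), 123--183.

\bibitem[KZ]{KZ} K. Kok and L. Zhou,
\emph{On the functoriality of refined unramified cohomology}, arXiv:2403.10198.

\bibitem[Pi]{Pi} A. Pirutka,
\emph{Invariants birationnels dans la suite spectrale de Bloch--Ogus}, arXiv:1106.3001.

\bibitem[P]{P} B. Poonen, \emph{Bertini theorems over finite fields},
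Ann. of Math. 160 (2004).

\bibitem[Ri]{Ri} J. Riou, \emph{Classes de Chern, morphismes de Gysin, puret\'e absolue},
Ast\'erisque 363--364 (2014), Expos\'e XVI, 301--349.

\bibitem[Ro]{Ro} M. Rost, \emph{Chow groups with coefficients}, Doc. Math. 1 (1996).

\bibitem[SS]{SS} S. Saito and K. Sato,
\emph{A finiteness theorem for zero-cycles over $p$-adic fields},
Ann. of Math. 172 (2010).

\bibitem[Sch]{Sch} C. Schnell, \emph{Primitive cohomology and the tube mapping},
Math. Z. 268 (2011); arXiv:0711.3927.

\bibitem[Se]{Se} J.-P. Serre, \emph{Zeta and $L$ functions},
in Arithmetical Algebraic Geometry, Harper and Row, 1965.

\bibitem[SGA4]{SGA4} M. Artin, A. Grothendieck and J.-L. Verdier,
\emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas}, Tome 3,
Lecture Notes in Math. 305, Springer, 1973.

\end{thebibliography}

\end{document}
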